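\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\PH}{\mathrm{PH}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\db}{\bar\partial}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
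\newtheorem{rem}[thm]{Remark}
\newtheorem{setup}[thm]{Set-up}

\begin{document}

\title{K\"ahler Moduli for Polarized Non-Uniruled Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a canonical continuous plurisubharmonic potential to every bounded family of polarized non-uniruled compact K\"ahler manifolds over a reduced base. It is strictly plurisubharmonic where the Kodaira--Spencer map is injective. It follows that every bounded open part of the moduli space of Fujiki and Schumacher is a K\"ahler space, without passing to a normalization. In particular, all compact subspaces of this moduli space are K\"ahler, and so is the moduli space of non-uniruled polarized projective manifolds with fixed Hilbert polynomial.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Complex spaces are assumed to be reduced and Hausdorff, with second countable connected components. We put $dd^c=i\partial\db$, and $K_X$ also stands for the class $2\pi c_1(K_X)$.
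\vspace*{15pt}

A polarized manifold is a pair $(X,\omega)$, where $X$ is a connected compact complex manifold and $\omega\in H^2(X,\bR)$ is a K\"ahler class. Fujiki \cite{Fuj84} and Schumacher \cite{Sch84} showed that the non-uniruled polarized manifolds of a given dimension $n$ have a Hausdorff coarse moduli space $M$. The basic question about its global geometry is whether $M$ inherits the positivity of the objects that it classifies.

Positive answers have required more than non-uniruledness. For integral polarizations and semiample $K_X$, Viehweg \cite{Vie95} proved quasi-projectivity. Jiang \cite{Jia26} extended this to klt good minimal models, after normalizing the moduli space. For arbitrary K\"ahler classes, Fujiki--Schumacher \cite{FS90} and Dervan--Naumann \cite{DN} constructed Weil--Petersson metrics on moduli of manifolds with constant scalar curvature metrics.

Some hypothesis is necessary. Contrary to the assertion of \cite{ST04}, Koll\'ar \cite{Kol06} realized every smooth toric variety as a moduli space of polarized uniruled manifolds. Such a moduli space can therefore be compact, smooth and not K\"ahler. He pointed out that this leaves open the case where $X$ is not uniruled and $K_X$ is not nef.

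We treat non-uniruled manifolds with arbitrary K\"ahler classes, assuming neither nefness nor the existence of special metrics. Recall that the invariant $\alpha(X,\omega)>0$ is the supremum of all $c$ such that $\int_Xe^{-c\psi}$ is bounded on the $\theta$-psh functions $\psi$ with $\sup\psi=0$. Here $\theta$ is any K\"ahler form in $\omega$. For $a\geq1$, we call $(X,\omega)$ \emph{$a$-bounded} if
\[
\alpha(X,\omega)>1/a\qquad\text{and}\qquad a\omega\pm K_X\text{ are K\"ahler classes}.
\]
The $a$-bounded manifolds form an open subset $M_a\subset M$, and $M$ is the increasing union of the $M_a$.

\begin{thm}[= Theorem \ref{thm:moduli}]\label{thm:A}
For every $a\geq1$, the space $M_a$ is K\"ahler.
\end{thm}

\begin{cor}[= Corollary \ref{cor:main}]\label{cor:B}
\leavevmode
\begin{enumerate}
\item Every relatively compact open subset of $M$ is K\"ahler.
\item The moduli space of non-uniruled polarized projective manifolds with fixed Hilbert polynomial is K\"ahler.
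\item A compact complex space with a finite map to $M$ is K\"ahler. If it is Moishezon and has rational singularities, then it is projective.
\end{enumerate}
\end{cor}

Thus Koll\'ar's complete non-projective examples have no non-uniruled counterpart. Theorem \ref{thm:A} does not settle everything: a component of $M$ with irrational polarization need not lie in a single $M_a$, and we do not prove that such a component is K\"ahler as a whole (Remark \ref{rem:unbounded}). Nor do we claim quasi-projectivity in (2).

Theorem \ref{thm:A} follows from a statement about families. It takes the place of the weak positivity theorem and the ampleness criterion in \cite{Vie95,Jia26}.

\begin{thm}[= Theorem \ref{thm:family}]\label{thm:C}
Fix $n$ and $a$. To every polarized family $\cX\to S$ of $a$-bounded non-uniruled $n$-folds one can attach continuous psh functions $F$ on small open subsets of $S$, such that:
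\begin{enumerate}
\item up to real parts of holomorphic functions, $F$ is well defined and commutes with base change and with isomorphisms of families;
\item $F$ is strictly psh near every point at which the Kodaira--Spencer map is injective.
\end{enumerate}
\end{thm}

\noindent\textbf{Sketch of the proof of Theorem \ref{thm:C}.}
A K\"ahler class has no sections, so we replace determinants of direct images by Monge--Amp\`ere energies. For a K\"ahler potential $\psi$ in $\omega$, let $E(\psi)$ be its energy. Let $tD_t(\psi)$ be, up to a constant, the energy of the K\"ahler--Einstein potential in $K_X+t\omega$ twisted by $t\psi$. The function $F$ is essentially
\[
\inf_\psi\big(D_\epsilon(\psi)+\delta D_A(\psi)-(1+\delta)E(\psi)\big),
\]
with $\epsilon,\delta$ small and $A$ large. Since $K_X$ is pseudoeffective, $K_X+\epsilon\omega$ is big for some $\epsilon<\alpha(X,\omega)$, and this makes the infimum finite. The inequality $\epsilon<\alpha$ corresponds to Viehweg's threshold condition, as in \cite[Theorem 1.2]{Jia26}.

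Over a disc, we fill in almost minimizing boundary values by solving a homogeneous Monge--Amp\`ere equation. Then $E$ becomes harmonic and $D_\epsilon,D_A$ become subharmonic, and $D_A$ detects the Kodaira--Spencer class. To avoid normalizing the base, we construct the ample models of $K_X+\epsilon\omega$ and their Deligne pairings over arbitrary reduced spaces. Finally, a K\"ahler reduction removes an ambiguity coming from $H^1(X,\cO_X)$.

Three recent preprints are essential inputs: Ou's characterization of uniruledness \cite{Ou25}, the K\"ahler minimal model program of Hacon--Xie \cite{HX26}, and the variation theorem of Li--P\u{a}un--Wang--Zhou \cite{LPWZ26}. Abundance is not used.

\section{Preliminaries}

\subsection{K\"ahler spaces and real line bundles}

A function is \emph{pluriharmonic} if it is locally the real part of a holomorphic function. These functions form a sheaf $\PH$, and there is an exact sequence
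\begin{equation}\label{eq:PH}
0\to\bR\to\cO\xrightarrow{\ \im\ }\PH\to0.
\end{equation}
Locally uniform limits of pluriharmonic functions are pluriharmonic.

A \emph{real line bundle} is a $\PH$-torsor. We write metrics additively. Thus a smooth metric is a collection of smooth local functions whose differences are the pluriharmonic transition functions, and its curvature is their common $dd^c$. Two smooth metrics on the same bundle differ by a smooth function. A space is \emph{K\"ahler} if some real line bundle has a smooth strictly psh metric.

\begin{thm}\label{thm:reg}
Let $S$ be a complex space.
\begin{enumerate}
\item \textup{\cite{FN80}} A continuous function on $S$ is psh if its pullback to every holomorphic disc is subharmonic.
\item \textup{\cite[Theorem 1]{Var89}} If $S$ has an open cover with continuous strictly psh functions whose differences are pluriharmonic, then $S$ is K\"ahler.
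\end{enumerate}
\end{thm}

\subsection{Polarized families}

\begin{defn}
A \emph{polarized family} is a proper smooth morphism $f:\cX\to S$ with connected fibers $X_s$, together with a section $\omega$ of $R^2f_*\bR$ which is K\"ahler on each fiber. A \emph{lift} is a real line bundle $\cL$ on $\cX$ whose curvature represents $\omega$ on each fiber.
\end{defn}

\begin{lemma}\label{lem:lift}
Over a small contractible Stein neighborhood of $0\in S$, lifts exist. Their isomorphism classes form a torsor under $H^0(S,R^1f_*\cO_\cX)/H^1(X_0,\bR)$.
\end{lemma}

\begin{proof}
The Hodge numbers are constant and $S$ is reduced, so the sheaves $R^jf_*\cO_\cX$ are locally free and commute with base change. The image of $\omega$ in $H^2(\cX,\cO_\cX)=H^0(S,R^2f_*\cO_\cX)$ vanishes at each point, hence is zero. Now apply \eqref{eq:PH}.
\end{proof}

\begin{thm}[\cite{Fuj84,Sch84}]\label{thm:FS}
In a polarized family of non-uniruled manifolds, $h^0(X_s,T_{X_s})$ is locally constant. The coarse moduli space $M$ is covered by open sets $S/G$, where $S$ is the base of a local universal polarized family and $G$ is a finite group. Moreover:
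\begin{enumerate}
\item the Kodaira--Spencer map is injective on every Zariski tangent space of $S$;
\item the family is locally isomorphic to its pullback by any element of $G$;
\item if points $s\in S$ and $s'\in S'$ of two charts have the same image in $M$, then the two families are identified by an isomorphism of germs $(S,s)\cong(S',s')$ over $M$.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{Ou25}]\label{thm:Ou}
A compact K\"ahler manifold $X$ is non-uniruled if and only if $K_X$ is pseudoeffective.
\end{thm}

\subsection{Deligne pairings of real line bundles}

Write $\theta_\varphi=\theta+dd^c\varphi$. The existence of the potentials below goes back to Varouchas \cite{Var89}. We also need their uniqueness up to pluriharmonic functions, so we give a construction, using Chern--Simons transgression and Dupont's simplicial forms \cite{Dup76}.

\begin{prop}\label{prop:Deligne}
Let $g:\cY\to S$ be proper and flat, with normal connected fibers of dimension $n$. Let $\theta$ be the curvature of a smooth metric on a real line bundle on $\cY$. Locally on $S$ there is a continuous function $P(\theta)$, canonical up to pluriharmonic functions, such that:
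\begin{enumerate}
\item $P$ commutes with base change and with isomorphisms;
\item $dd^cP(\theta)=g_*\theta^{n+1}$ if $S$ is smooth;
\item $P(\theta_\varphi)=P(\theta)+\sum_{j=0}^n\int_{Y_s}\varphi\,\theta^j\wedge\theta_\varphi^{n-j}$ for smooth $\varphi$.
\end{enumerate}
\end{prop}

\begin{proof}
Cover a neighborhood of $Y_0$ by finitely many open sets $U_j$ on which $\theta=dd^c\varphi_j$, with $\varphi_j-\varphi_k=\re f_{kj}$ and $f_{kj}=-f_{jk}$ holomorphic. A simplicial form is a compatible collection of forms on the products $\Delta^I\times\bigcap_{j\in I}U_j$, polynomial in the barycentric coordinates $t_j$. We use simplicial forms with locally constant, holomorphic, or smooth coefficients. Each of these complexes computes the corresponding \v Cech hypercohomology. Let $\Fil$ be the filtration by holomorphic degree along $\cY$. Put
\[
\xi=-\tfrac i2\sum_{k,j}t_kf_{kj}\,dt_j,\qquad
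\eta=-i\sum_jt_j\,\partial\varphi_j,\qquad
\Lambda=\sum_jt_j\varphi_j,
\]
\[
\Theta=\tfrac i2\sum_{k,j}t_k\,dt_j\wedge df_{kj},\qquad
C=\tfrac i2\sum_{k,j}f_{kj}\,dt_k\wedge dt_j .
\]
Then $d\xi=\Theta-C$ and $d\eta=\theta-\Theta$. The form $\zeta=\xi+\eta+\frac i2d\Lambda$ is real. Since $\sum dt_j=0$ and $f_{kj}+f_{jl}+f_{lk}$ is locally an imaginary constant, $C$ has real locally constant coefficients.

Let $h_m$ be the complete symmetric polynomial of degree $m$. A direct computation gives
\begin{equation}\label{eq:CS}
\begin{gathered}
\xi\,h_n(\Theta,C)+\eta\,h_n(\theta,\Theta)=\zeta\,h_n(\theta,C)+dW,\\
W=\xi\wedge\eta\,h_{n-1}(\theta,\Theta,C)-\tfrac i2\Lambda\,h_n(\theta,C).
\end{gathered}
\end{equation}

We have $H^q(Y_0,\bR)=0$ for $q>2n$, and $R^qg_*$ vanishes on coherent sheaves for $q>n$. So, after refining the cover and shrinking $S$, we can write $C^{n+1}=dR$, where $R$ has real locally constant coefficients. The holomorphic form $\xi h_n(\Theta,C)+R$ has differential $\Theta^{n+1}\in\Fil^{n+1}$. It defines a germ of $R^{2n+1}g_*\Omega_\cY^{\leq n}=0$. Hence
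\[
\xi\,h_n(\Theta,C)+R=dT+\beta',
\]
with $T,\beta'$ holomorphic and $\beta'\in\Fil^{n+1}$. Put $\beta=\beta'+\eta h_n(\theta,\Theta)$ and $\Gamma=\im(W-T)$. By \eqref{eq:CS},
\begin{equation}\label{eq:Gamma}
\beta\in\Fil^{n+1},\qquad d\beta=\theta^{n+1},\qquad\im\beta=d\Gamma .
\end{equation}
Substitute a partition of unity for the $t_j$. This preserves $\Fil$ and turns $\Gamma$ into a smooth $2n$-form on $\cY$. Define
\[
P(\theta)(s)=-2\int_{Y_s}\Gamma ,
\]
which is continuous in $s$. Comparing types in \eqref{eq:Gamma} gives $\theta^{n+1}=-2dd^c\Gamma^{n,n}$, whence (2).

We check independence of the choices. On a fiber $\beta$ vanishes, so the simplicial form $\Gamma$ is closed there. By Stokes' formula, $P$ does not depend on the partition of unity. Two choices of $R$ differ by the differential of a real form. So two choices of $T$ differ, up to a real form, by a cocycle for $R^{2n}g_*\Omega_\cY^{\leq n}$. This sheaf is a quotient of $R^ng_*\Omega^n_\cY$. The integral of a class in $H^n(\cY,\Omega^n_\cY)$ over an analytic family of compact $n$-cycles is holomorphic \cite{BV89}, so $P$ changes by a pluriharmonic function. After refinement, any two systems $(U_j,\varphi_j,f_{kj})$ are subsystems of a third. Thus $P$ is canonical. All the data pull back, which gives (1).

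For (3), replace $\varphi_j$ by $\varphi_j+x\varphi$ with $x\in\bR$, and keep $R$ and $T$. Fix $s$, and let $e(x)$ be the difference of the two sides of (3) for $x\varphi$. It depends only on the restriction of the data to $Y_s$. Apply (2) to $Y_s\times\bC\to\bC$ with the potentials $\varphi_j+x(z)\varphi$, where $x(z)$ is any smooth real function. We find that $e(x(z))$ is always harmonic. Hence $e$ is constant, and $e(0)=0$.
\end{proof}

If $\theta$ is K\"ahler on the fibers, of volume $V$, we put $p_\theta=P(\theta)/((n+1)V)$.

\subsection{Monge--Amp\`ere energy}

We refer to \cite{BEGZ10,GZ17} for pluripotential theory. Let $(Y,\vartheta)$ be a compact normal K\"ahler space of volume $V$. The energy of a bounded $\vartheta$-psh function is
\[
E_\vartheta(u)=\frac1{(n+1)V}\sum_{j=0}^n\int_Yu\,\vartheta^j\wedge\vartheta_u^{n-j}.
\]
In general $E_\vartheta(u)=\lim_lE_\vartheta(\max(u,-l))$. The energy is increasing and concave. For bounded $u,v$ it satisfies
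\begin{equation}\label{eq:concave}
E_\vartheta(u)-E_\vartheta(v)\leq V^{-1}\int_Y(u-v)\,\vartheta_v^n .
\end{equation}
On a manifold, functions of finite energy have zero Lelong numbers. If $u$ is bounded and $\vartheta$-psh on the total space of a family $g$ over a disc, then integration by parts gives, in the sense of distributions,
\begin{equation}\label{eq:curv}
dd^c\big(E_\vartheta(u|_{Y_z})+p_\vartheta\big)=\frac{g_*\vartheta_u^{n+1}}{(n+1)V}\geq0 .
\end{equation}

\begin{lemma}\label{lem:approx}
Let $U\subset Y_{\rm reg}$ be Zariski open and dense, let $\mu$ be a finite measure on $U$, and let $u$ be bounded and $\vartheta$-psh. For each $\eta>0$ there is a smooth strictly $\vartheta$-psh function $v\leq\sup u+1$, constant outside a compact subset of $U$, with
\[
\int(v-u)_+\,d\mu\leq\eta,\qquad\int(u-v)_+\,\vartheta_v^n\leq\eta,\qquad|E_\vartheta(u)-E_\vartheta(v)|\leq\eta .
\]
\end{lemma}

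\begin{proof}
Take a projective resolution $Y'\to Y$ which is an isomorphism over $U$. There is a function $\chi\leq\inf u$, smooth on $U$ and tending to $-\infty$ along $Y\setminus U$, such that $\vartheta_\chi$ dominates a K\"ahler form $\omega'$ on $Y'$. By \cite{Dem92} there are smooth functions $u_j\downarrow u$ on $Y'$ with $\vartheta_{u_j}\geq-x_j\omega'/2$ and $x_j\downarrow0$.

Let $v_j$ be a regularized maximum of $(1-x_j)u_j+x_j\chi$ and the constant $\inf u-3$. These functions are smooth, strictly $\vartheta$-psh, uniformly bounded, and constant near $Y\setminus U$. They satisfy
\[
u-x_j(u-\chi)\leq v_j\leq u_j .
\]
The integrals $\int(u-\chi)\vartheta_{v_j}^n$ are bounded by the Chern--Levine--Nirenberg inequality. This gives the first two estimates for large $j$. The third follows from \eqref{eq:concave}, after adding $\vartheta_u^n$ to $\mu$.
\end{proof}

\subsection{Twisted K\"ahler--Einstein metrics}

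Let $\cX\to\Delta$ be a proper submersion over a disc, and let $\beta$ be a K\"ahler form on $\cX$. Let $\Omega$ be a smooth fiberwise volume form, and let $\kappa=dd^c\log\Omega$ be the resulting curvature of $K_{\cX/\Delta}$. Assume that every $K_{X_z}$ is pseudoeffective. By \cite{BEGZ10}, each fiber has a unique $(\kappa+\beta)$-psh function $\varphi_z$ with minimal singularities such that
\[
\langle(\kappa+\beta+dd^c\varphi_z)^n\rangle=e^{\varphi_z}\Omega .
\]

\begin{thm}\label{thm:KE}
\leavevmode
\begin{enumerate}
\item \textup{\cite{LPWZ26}} Locally over $\Delta$, there is a $(\kappa+\beta)$-psh function on $\cX$ which restricts to $\varphi_z$ for almost every $z$.
\item \textup{\cite{Sch12,Pau17}} Suppose that the classes $K_{X_z}+[\beta]$ are K\"ahler. Then $\rho=\kappa+\beta+dd^c\varphi$ is smooth on $\cX$. Write $\rho^{n+1}=(n+1)c(\rho)\,\rho^n\wedge i\,dz\wedge d\bar z$, and let $v$ be the $\rho$-horizontal lift of $\partial/\partial z$. On each fiber,
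\[
(1-\Delta_\rho)\,c(\rho)=|\db v|_\rho^2+|v|_\beta^2 .
\]
\end{enumerate}
\end{thm}

\subsection{Adjoint models in families}

We use the following results of the minimal model program.

\begin{thm}\label{thm:MMP}
\leavevmode
\begin{enumerate}
\item \textup{\cite[Theorem 1.4]{HX26}} Let $Y$ be a compact K\"ahler space with canonical singularities, and let $\beta$ be a K\"ahler class with $K_Y+\beta$ nef. Then $K_Y+\beta$ is the pullback of a K\"ahler class under a projective contraction $Y\to W$, and $-K_Y$ is ample over $W$.
\item \textup{\cite[Theorem 1.5]{HX26}} If $\omega$ is a K\"ahler class on a compact manifold $X$ and $t>0$, then there is a terminating $(K_X+t\omega)$-minimal model program with scaling of $\omega$.
\item \textup{\cite{DHP24,Fuj22}} If $g_0:Y\to W$ is projective and bimeromorphic and $Y$ is canonical, then $\bigoplus_mg_{0*}\cO_Y(mK_Y)$ is locally finitely generated.
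\item \textup{\cite{Kaw99}, \cite[Chapter VI]{Nak04}} If such a $g_0$ is the central fiber of a projective morphism $g:\cY\to\cW$ of flat families over a disc, then $g_*\cO_\cY(mK_\cY)\to g_{0*}\cO_Y(mK_Y)$ is surjective for $m\geq1$.
\end{enumerate}
\end{thm}

Over a disc, the extension of a minimal model program from the central fiber is known by \cite{Kol21,HLR26,HX26}. We need a functorial version over singular bases.

\begin{prop}\label{prop:model}
Let $\cX\to S$ be a polarized family of non-uniruled manifolds, let $\cL$ be a lift, and let $t>0$. Locally on $S$ there are a proper flat family $\cZ\to S$ with normal connected fibers, a real line bundle $\cA$ on $\cZ$, a common Zariski open subset $\cU$ of $\cX$ and $\cZ$, and an isomorphism $\cA\cong K_{\cX/S}+t\cL$ on $\cU$, such that:
\begin{enumerate}
\item $\cA$ has a smooth metric which is K\"ahler on the fibers;
\item $Z_s\setminus\cU$ has codimension at least two in $Z_s$ for every $s$;
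\item a smooth metric on $\cA$ minus a smooth metric on $K_{\cX/S}+t\cL$ is bounded above on $\cU$, locally over $S$.
\end{enumerate}
The construction is canonical and commutes with base change. If $K_{X_s}+t\omega$ is K\"ahler for all $s$, then $\cZ=\cU=\cX$.
\end{prop}

\begin{proof}
We work near $0\in S$ and construct a sequence of pairs $(\cY,\cL_\cY)$, beginning with $(\cX,\cL)$. Each $\cY\to S$ is proper and flat, $K=K_{\cY/S}$ is $\mathbb Q$-Cartier, and the central fiber $Y$ is canonical. The numbers $x$ for which $K+x\cL_\cY$ is K\"ahler on $Y$ form an open interval $(\tau,\tau')$ with $\tau'>t$. If $\tau<t$, we stop and put $\cZ=\cY$. Assume that $\tau\geq t$.

\textit{Step 1.} We first construct the contraction.

The class $K+\tau\cL_\cY$ is nef on $Y$, and it is big by Theorem \ref{thm:Ou}. It is a positive multiple of the sum of $K_Y$ and a K\"ahler class. Theorem \ref{thm:MMP}(1) gives a bimeromorphic contraction $g_0:Y\to W$. Relative vanishing gives $R^jg_{0*}\cO_Y=0$ for $j>0$. By \cite[11.4]{KM92}, $g_0$ extends to $g:\cY\to\cW$ with $\cW$ flat over $S$. After shrinking $S$, the fibers of $\cW$ are normal, $-K$ is $g$-ample, and $Rg_*\cO_\cY=\cO_\cW$ compatibly with base change.

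A pluriharmonic function near a fiber of $g$ is constant on that fiber. Its conjugate can be normalized to vanish there, and is then single valued. Hence $g_*\PH=\PH$. Also $R^1g_*\PH=R^2g_*\bR$ by \eqref{eq:PH}. The section of this sheaf defined by $K+\tau\cL_\cY$ vanishes along $W$, and therefore near $W$. So the direct image $\mathcal B$ of $K+\tau\cL_\cY$ is a real line bundle on $\cW$, K\"ahler on $W$, with $g^*\mathcal B=K+\tau\cL_\cY$. If $\tau=t$, we stop and put $(\cZ,\cA)=(\cW,\mathcal B)$.

\textit{Step 2.} Next we show that the relative canonical algebra is flat.

Let $rK$ be Cartier, and put $R_m=g_*\cO_\cY(mrK)$. We claim that, along $W$, the sheaf $R_m$ is flat over $S$ with fiber $g_{0*}\cO_Y(mrK_Y)$.

Fix a point of $W$ and let $O=\cO_{S,0}$, with maximal ideal $\mathfrak m$. Let $P^\bullet$ be the \v Cech complex of $\cO_\cY(mrK)$ for a cover of the corresponding fiber of $g$ by Stein compact sets. Its terms are flat over $O$. Put $Q=\operatorname{coker}(P^0\to P^1)$. For a local Artin $O$-algebra $O'$, the cokernel of
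\[
H^0(P^\bullet\otimes O')\to H^0(P^\bullet\otimes\bC)
\]
is $\operatorname{Tor}_1^{O'}(Q\otimes O',\bC)$. Thus this map is surjective exactly when $Q\otimes O'$ is flat. In that case $H^0(P^\bullet\otimes O')$ is flat and commutes with base change. By Theorem \ref{thm:MMP}(4), this holds for $O'=\bC[z]/(z^N)$ along every holomorphic arc through $0$.

Resolve $S$, and choose a point over $0$ for each branch. Given $k$, the functions in $O$ which vanish to sufficiently high order $N$ at these points lie in $\mathfrak m^k$ \cite{Izu85}. Vanishing to order $N$ is detected by finitely many arcs. So there is an ideal $J\subset\mathfrak m^k$ such that $O/J$ embeds, by means of arcs, in a finite product of rings $\bC[z]/(z^N)$. Flatness descends along injective maps from Artin rings \cite[Tag 051L]{Stacks}. Hence $Q\otimes O/\mathfrak m^k$ is flat for every $k$. The claim follows from the theorem on formal functions and the local criterion of flatness.

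\textit{Step 3.} We now pass to the next model.

By Theorem \ref{thm:MMP}(3), we can choose $r$ so that the algebra of the central fiber is generated in degree one. By Step 2 and Nakayama's lemma, $R_1$ generates $\bigoplus R_m$ along $W$. Let $g^+:\cY^+\to\cW$ be the blow-up of $R_1$, that is, the relative Proj of the algebra generated by $R_1$. It is flat over $S$ near the central fiber. That fiber is the relative canonical model $Y^+$, which is canonical and small over $W$.

After shrinking $S$, all fibers of $\cY^+$ are normal and small over those of $\cW$, and $\cO(1)=\cO(rK_{\cY^+/S})$. Define $\cL_{\cY^+}$ by $K+\tau\cL_{\cY^+}=g^{+*}\mathcal B$. On both $\cY$ and $\cY^+$ we have, omitting pullbacks,
\begin{equation}\label{eq:convex}
K+x\cL=\tfrac x\tau\,\mathcal B+\big(1-\tfrac x\tau\big)K .
\end{equation}
So this class is K\"ahler on $Y^+$ for $x$ slightly below $\tau$, and we may continue.

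\textit{Step 4.} It remains to prove termination and the stated properties.

For a divisor $D$ over $X_0$, consider the minimal multiplicity of $K_{X_0}+x\omega$ along $D$ as a function of $x\geq t$. It is affine between consecutive thresholds of the program in Theorem \ref{thm:MMP}(2). On the interval belonging to our model $Y$ it is also affine, and its constant term is the difference of the discrepancies of $D$ over $Y$ and over $X_0$. Some discrepancy increases strictly from $Y$ to $Y^+$. So each of our thresholds $\tau>t$ is one of the finitely many thresholds of that program, and the process stops.

Let $\cU$ be the locus where all the steps are isomorphisms. Then (1) is clear, and (2) holds because no step extracts a divisor on a fiber. The bundle $rK_{\cY^+/S}$ is generated over $\cW$ by sections which are regular on $\cY$. Hence a smooth metric on $K_{\cY^+/S}$ minus one on $K_{\cY/S}$ is bounded above. Together with \eqref{eq:convex} for $x=t$, this gives (3).

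Finally, each step has an intrinsic description. The space $\cW$ is the quotient of $\cY$ by the fiberwise contractions of $K+\tau\cL_\cY$, with structure sheaf $g_*\cO_\cY$. The space $\cY^+$ is the unique flat family over $S$, projective over $\cW$, whose fibers are normal and small over those of $\cW$ and whose relative canonical divisor is $\mathbb Q$-Cartier and ample over $\cW$. Indeed, by Hartogs extension in flat families with normal fibers, its relative canonical algebra is determined by $\cW$. Both descriptions are stable under base change. At a nearby point of $S$ the same steps occur, except that some may be isomorphisms.
\end{proof}

\section{Plurisubharmonicity of the Minimal Energy}

\begin{setup}\label{setup}
Fix $n$ and $a\geq1$, and put
\[
\epsilon=1/a,\qquad A=a+1,\qquad B=(n+1)^2A^n(2A+1)^n,\qquad\delta=1/(2B).
\]
Let $f:\cX\to S$ be a polarized family of $a$-bounded non-uniruled $n$-folds with a lift $\cL$. We work near $0\in S\subset\bC^N$ and shrink $S$ freely. The letters $C$ and $c$ denote positive constants which are uniform on $S$.

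Choose a smooth metric on $\cL$ with curvature $\theta$, and a fiberwise volume form $\Omega$ with curvature $\kappa$. For $t\in\{\epsilon,A\}$, let $\cZ_t$ and $\cU_t$ be given by Proposition \ref{prop:model}. We obtain a fiberwise K\"ahler form $\vartheta_t$ on $\cZ_t$ and a smooth function $w_t\leq C$ on $\cU_t$ with
\[
\vartheta_t=\kappa+t\theta+dd^cw_t .
\]
By Proposition \ref{prop:model}(2) and (3), the map $u\mapsto u+w_t$ identifies the $\vartheta_t$-psh functions on $Z_{t,s}$ with the $(\kappa+t\theta)$-psh functions on $X_s$.

For a $\theta$-psh function $\psi$ of finite energy on $X_s$, define
\begin{align*}
D_t(s,\psi)&=\frac1t\,\sup_u\Big(E_{\vartheta_t}(u)-\log\int_{X_s}e^{u+w_t-t\psi}\,\Omega\Big),\\
\Phi(s,\psi)&=D_\epsilon(s,\psi)+\delta D_A(s,\psi)-(1+\delta)E_\theta(\psi).
\end{align*}
Here $u$ runs over the bounded $\vartheta_t$-psh functions on $Z_{t,s}$. The expression being maximized is the Ding-type functional of \cite{BBGZ13}. Each $D_t$ is increasing in $\psi$ and commutes with adding constants, so $\Phi$ is unchanged by adding constants. Let $\cH_s$ be the set of smooth strictly $\theta$-psh functions on $X_s$, and put
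\[
p=\frac{p_{\vartheta_\epsilon}}\epsilon+\frac{\delta\,p_{\vartheta_A}}A-(1+\delta)p_\theta,
\qquad
F_\cL(s)=p(s)+\inf_{\psi\in\cH_s}\Phi(s,\psi).
\]
\end{setup}

A change of the reference metrics translates $u$ and $\psi$ and leaves the measure $e^{u+w_t-t\psi}\Omega$ unchanged. By Proposition \ref{prop:Deligne}(3), it also leaves $E_\theta+p_\theta$ and $E_{\vartheta_t}+p_{\vartheta_t}$ unchanged. Therefore, \emph{up to pluriharmonic functions, $F_\cL$ depends only on the isomorphism class of $(\cX,\cL)$, and it commutes with base change}.

We use this freedom as follows. On $X_0$, choose K\"ahler forms $\theta_\pm$ in $a\omega\pm K_{X_0}$, and arrange that $\theta=(\theta_++\theta_-)/2a$ and $\kappa=(\theta_+-\theta_-)/2$ there. Then $\cZ_A=\cX$, and we can take $w_A=0$, with
\begin{equation}\label{eq:pinch}
\theta\leq\vartheta_A\leq2A\theta\quad\text{on every fiber}.
\end{equation}
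After adding a multiple of $dd^c|s|^2$, we may also assume that $\theta$ is K\"ahler on $\cX$.

Convergence of functions on varying fibers is understood in holomorphic product charts of $\cX$. The usual compactness theorem for quasi-psh functions applies in these charts. So does the theorem of Demailly--Koll\'ar \cite{DK01}: if $\psi_k\to\psi$ in $L^1$ and $e^{-x'\psi}$ is integrable for some $x'>x>0$, then $e^{-x\psi_k}\to e^{-x\psi}$ in $L^1$. It follows that $\alpha(X_s,\omega)$ is lower semicontinuous, so that $M_a$ is open. It also follows that
\begin{equation}\label{eq:alpha}
\int_{X_s}e^{-\epsilon\psi}\,\Omega\leq C\quad\text{whenever }\psi\text{ is $\theta$-psh and }\sup\psi=0 .
\end{equation}

The next lemma is close to results of \cite{DGG23,PT} on one-parameter families.

\begin{lemma}\label{lem:compact}
Let $s_k\to s$, and let $u_k$ be $\vartheta_t$-psh on $Z_{t,s_k}$ with $\sup u_k=0$. Along a subsequence, $u_k+w_t\to u+w_t$ in $L^1$, where $u\leq0$ is $\vartheta_t$-psh on $Z_{t,s}$ and
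\[
\limsup E_{\vartheta_t}(u_k)\leq E_{\vartheta_t}(u).
\]
The same holds for $\theta$-psh functions on the fibers of $\cX$, with $w_t$ omitted.
\end{lemma}

\begin{proof}
We drop the index $t$. Let $z\in Z_s\setminus\cU$, and embed $\cZ$ near $z$ in $\bC^m\times S$. Choose a linear map $\pi:\bC^m\to\bC^{n-1}$ which is finite on $Z_s\setminus\cU$ at $z$, and a small ball around $z$. For $(z',s')\in\cZ$ near $(z,s)$, the slices $\pi^{-1}(\pi(z'))\cap Z_{s'}$ meet the boundary of the ball inside a fixed compact subset of $\cU$. These slices have no isolated points, so the maximum principle applies to them. Covering $Z_s$ by finitely many neighborhoods, we find a compact set in $\cU$ on which $\sup u_k\geq-C$ for large $k$.

Thus the quasi-psh functions $u_k+w$ on $X_{s_k}$ have bounded suprema, and a subsequence converges. Since $Z_s$ is normal, the limit has the form $u+w$.

Apply Lemma \ref{lem:approx} to $u^l=\max(u,-l)$. Extend the resulting function $v$ smoothly to $\cZ$, keeping it constant near $\cZ\setminus\cU$. It is strictly $\vartheta$-psh on the nearby fibers. By \eqref{eq:concave}, Fatou's lemma and the continuity of fiber integrals,
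\[
\limsup E_\vartheta(u_k)\leq E_\vartheta(v)+V^{-1}\int_{Z_s}(u-v)\,\vartheta_v^n\leq E_\vartheta(u^l)+\eta+\eta/V .
\]
Let $\eta\to0$ and $l\to\infty$. The argument for $(\cX,\theta)$ is the same.
\end{proof}

In particular, a limit of normalized potentials of bounded energy has zero Lelong numbers. By \cite{DK01}, for all $x,C_1>0$ there is a constant $C$ such that
\begin{equation}\label{eq:skoda}
\int_{X_s}e^{-x\psi}\,\Omega\leq C\quad\text{whenever }\sup\psi=0\text{ and }E_\theta(\psi)\geq-C_1 .
\end{equation}

\begin{lemma}\label{lem:contD}
Let $s_k\to s$, and let $\psi_k\to\psi$ in $L^1$, where all these potentials have finite energy. Then $D_t(s_k,\psi_k)\to D_t(s,\psi)$.
\end{lemma}

\begin{proof}
We have $e^{-t\psi_k}\to e^{-t\psi}$ in $L^1$. Lemma \ref{lem:compact} shows that $D_t$ is finite. Apply it to almost maximizing functions $u_k$ with supremum zero, and truncate their limit. This gives $\limsup D_t(s_k,\psi_k)\leq D_t(s,\psi)$.

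By Lemma \ref{lem:approx}, with $\mu=e^{w_t-t\psi}\Omega$, the supremum defining $D_t(s,\psi)$ may be taken over smooth strictly $\vartheta_t$-psh functions that are constant near the complement of $\cU_t$. These extend to the nearby fibers, which gives the opposite inequality.
\end{proof}

\begin{prop}\label{prop:cont}
For $\psi\in\cH_s$ with $\sup\psi=0$, we have
\begin{equation}\label{eq:coercive}
\Phi(s,\psi)\geq-\tfrac12E_\theta(\psi)-C .
\end{equation}
The function $F_\cL$ is finite and continuous.
\end{prop}

\begin{proof}
Taking $u=0$ and using \eqref{eq:alpha}, we get $D_\epsilon(s,\psi)\geq-C$.

To bound $D_A$, let $v$ be the largest $\theta$-psh function below $A\psi$. Its Monge--Amp\`ere measure is carried by $\{v=A\psi\}$, and $\theta_v=\theta+A\,dd^c\psi\leq A\theta_\psi$ almost everywhere on that set \cite{Ber19}. With $V=\omega^n$, we obtain
\[
E_\theta(v)\geq V^{-1}\int v\,\theta_v^n\geq A^{n+1}V^{-1}\int\psi\,\theta_\psi^n\geq(n+1)A^{n+1}E_\theta(\psi).
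\]
By \eqref{eq:pinch}, the function $v\leq0$ is $\vartheta_A$-psh, and
\[
E_{\vartheta_A}(v)\geq V^{-1}\int v\,(2A\theta+\theta_v)^n\geq(n+1)(2A+1)^nE_\theta(v).
\]
Since $e^{v-A\psi}\leq1$, this yields $D_A(s,\psi)\geq BE_\theta(\psi)-C$. Now \eqref{eq:coercive} follows from $\delta B=1/2$ and $E_\theta(\psi)\leq0$.

Elements of $\cH_s$ extend to nearby fibers, so $F_\cL$ is upper semicontinuous by Lemma \ref{lem:contD}. For lower semicontinuity, let $s_k\to s$ and take almost minimizing $\psi_k\in\cH_{s_k}$ with supremum zero. Their energies are bounded by \eqref{eq:coercive}. By Lemmas \ref{lem:compact} and \ref{lem:contD}, a subsequence converges to a potential $\psi$ of finite energy with $\Phi(s,\psi)\leq\liminf\Phi(s_k,\psi_k)$. Finally, $\psi$ is a decreasing limit of elements of $\cH_s$ \cite{Dem92}, and $\Phi$ is continuous along such a sequence. Hence $\Phi(s,\psi)\geq\inf_{\cH_s}\Phi(s,\cdot)$.
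\end{proof}

When a disc $\gamma:\Delta\to S$ is given, we pull back all the data to $\Delta$ and keep the same notation.

\begin{prop}\label{prop:sub}
Let $\gamma:\Delta\to S$ be holomorphic, and let $\psi$ be a smooth strictly $\theta$-psh function on $\cX_\Delta$. Put $d_t(z)=tD_t(z,\psi_z)+p_{\vartheta_t}(z)$.
\begin{enumerate}
\item The functions $d_\epsilon$ and $d_A$ are subharmonic.
\item Suppose that the Kodaira--Spencer map is injective at $0$. If $E_\theta(\psi_z)-\sup\psi_z\geq-C_1$ for all $z$, then $d_A-c|\gamma|^2$ is subharmonic. The constant $c>0$ depends on $C_1$, but not on $\gamma$ or $\psi$.
\end{enumerate}
\end{prop}

\begin{proof}
(1). Apply Theorem \ref{thm:KE} with $\beta=t\theta_\psi$, and put $u_z=\varphi_z+t\psi_z-w_t$. This is a bounded $\vartheta_t$-psh function on $Z_{t,z}$ satisfying
\[
(\vartheta_t+dd^cu_z)^n=e^{u_z+w_t-t\psi_z}\Omega .
\]
By \eqref{eq:concave} and Jensen's inequality, it attains the supremum defining $D_t$. So $tD_t(z,\psi_z)=E_{\vartheta_t}(u_z)-\log V_t$, where $V_t$ is the constant volume of the fibers.

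By Theorem \ref{thm:KE}(1), the $u_z$ are, for almost all $z$, the restrictions of a $\vartheta_t$-psh function $u$ on $\cU_t$. It extends to the normal space $\cZ_t$ by Proposition \ref{prop:model}(2). Apply \eqref{eq:curv} to $\max(u,-l)$ and let $l\to\infty$. We get $dd^cd_t\geq0$, and $d_t$ is continuous by Lemma \ref{lem:contD}.

(2). Let $\rho$ and $v$ be as in Theorem \ref{thm:KE}(2), for $t=A$. Integrating the formula there gives
\begin{equation}\label{eq:WP}
\frac{\partial^2d_A}{\partial z\,\partial\bar z}\geq\frac1{V_A}\int_{X_z}|\db v|_\rho^2\,\rho^n .
\end{equation}

\textit{Step 1.} We compare $\rho$ with $\theta$ on a fixed fiber.

Normalize $\sup\psi=0$ and write $\vartheta=\vartheta_A$. Then $\rho=\vartheta_u$ and $\rho^n=e^{u-A\psi}\Omega$. Integrating this equation and using \eqref{eq:skoda} bounds $\sup u$. Ko\l odziej's estimate, which is uniform in smooth families \cite{DGG23}, then gives $|u|\leq C$.

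We follow \cite{Pau08} for the Laplacian estimate. The Aubin--Yau inequality, together with $\operatorname{tr}_\vartheta\theta_\psi\leq\operatorname{tr}_\vartheta\rho\cdot\operatorname{tr}_\rho\theta_\psi$, gives
\[
\Delta_\rho(\log\operatorname{tr}_\vartheta\rho+A\psi)\geq-C\operatorname{tr}_\rho\vartheta .
\]
At a maximum point of $\log\operatorname{tr}_\vartheta\rho+A\psi-(C+1)u$, the trace $\operatorname{tr}_\rho\vartheta$ is therefore bounded. The equation then implies $\rho\leq Ce^{-A\psi}\theta$ everywhere. Since also $\rho^n\geq c\,\Omega$, the ratio of any two eigenvalues of $\rho$ with respect to $\theta$ is at most $Ce^{-nA\psi}$. By Cauchy--Schwarz and \eqref{eq:skoda},
\begin{equation}\label{eq:L1}
\Big(\int_{X_z}|\db v|_\theta\,\Omega\Big)^2\leq C\int_{X_z}|\db v|^2_\rho\,\rho^n .
\end{equation}

\textit{Step 2.} We bound the left side from below.

We claim that, for $s$ near $0$ and $\xi\in T_sS$, every smooth representative of the Kodaira--Spencer class of $\xi$ has $L^1$ norm at least $c|\xi|$. Product charts and a partition of unity give representatives $\nu(\xi)$ that depend continuously on $(s,\xi)$. If the claim fails, there are $s_k\to0$, unit vectors $\xi_k\to\xi\in T_0S$, and vector fields $y_k$ on $X_{s_k}$ with $\nu(\xi_k)+\db y_k\to0$ in $L^1$.

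We may take $y_k$ orthogonal to the holomorphic vector fields. These form a vector bundle over $S$ by Theorem \ref{thm:FS}. A sequence of vector fields which is bounded in $L^1$ together with its $\db$ is precompact in $L^1$. If $\|y_k\|_{L^1}$ were unbounded, rescaling would therefore produce a nonzero holomorphic vector field on $X_0$ orthogonal to itself. So a subsequence of $y_k$ converges, and $\nu(\xi)$ is $\db$-exact. This contradicts injectivity.

The form $\db v$ represents the Kodaira--Spencer class of $\gamma'(z)$. Hence (2) follows from the claim, \eqref{eq:WP} and \eqref{eq:L1}.
\end{proof}

\begin{thm}\label{thm:psh}
In Set-up \ref{setup}, the function $F_\cL$ is continuous and psh. If the Kodaira--Spencer map is injective at $0$, then $F_\cL$ is strictly psh near $0$.
\end{thm}

\begin{proof}
Let $\gamma$ be a holomorphic map from a neighborhood of $\overline\Delta$ to $S$. By Proposition \ref{prop:cont} and Theorem \ref{thm:reg}(1), it suffices to prove the mean value inequality for $F_\cL\circ\gamma-c|\gamma|^2$. Here $c=0$ in general, while $c$ must be positive and independent of $\gamma$ in the injective case.

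\textit{Step 1.} We choose boundary values.

Fix $0<\eta<1$. Over each point of $\partial\Delta$, choose a smooth potential with supremum zero which minimizes $\Phi$ up to $\eta$, and extend it to the nearby fibers. By continuity, finitely many of these extensions minimize $\Phi$ up to $2\eta$ on arcs covering $\partial\Delta$. Join consecutive ones by convex combinations over very short arcs. On these combinations $\Phi$ is bounded independently of the lengths of the arcs.

We obtain a smooth family $\psi_z\in\cH_z$, $z\in\partial\Delta$, such that
\begin{equation}\label{eq:boundary}
\int_{\partial\Delta}\big(\Phi(z,\psi_z)+p(z)\big)\leq\int_{\partial\Delta}F_\cL\circ\gamma+3\eta ,
\end{equation}
where $\partial\Delta$ has total mass one. By \eqref{eq:coercive} and the concavity of the energy, we may arrange that $\psi_z\leq1$ and $E_\theta(\psi_z)\geq-C$, with $C$ independent of $\gamma$ and $\eta$.

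\textit{Step 2.} We fill in the disc.

The boundary values have a smooth strictly $\theta$-psh extension: extend them as fiberwise K\"ahler potentials, and add a large multiple of $|z|^2-1$. By \cite{Bou12}, there is a continuous $\theta$-psh function $\Psi$ on $\cX_{\overline\Delta}$ with these boundary values and with $\theta_\Psi^{n+1}=0$.

By \eqref{eq:curv}, the continuous function $E_\theta(\Psi_z)+p_\theta$ is harmonic. Hence $E_\theta(\Psi_z)\geq-C$ on $\Delta$. Moreover,
\[
dd^c\Big(V^{-1}\int_{X_z}\Psi\,\theta^n+(n+1)p_\theta\Big)=V^{-1}f_*(\theta_\Psi\wedge\theta^n)\geq0 .
\]
So the fiberwise means of $\Psi$ are bounded above, and then so are its suprema. Thus $E_\theta(\Psi_z)-\sup\Psi_z\geq-C_1$, with $C_1$ independent of $\gamma$ and $\eta$.

\textit{Step 3.} We conclude.

For $0<x<1$, the function $(1-x)\Psi+x|z|^2$ is strictly $\theta$-psh. By Richberg's theorem, $\Psi$ is therefore a locally uniform limit of smooth strictly $\theta$-psh functions. Each $D_t$ is $1$-Lipschitz for the supremum norm. So Proposition \ref{prop:sub} and Step 2 show that
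\[
\Phi(z,\Psi_z)+p(z)-c|\gamma(z)|^2
\]
is subharmonic, with $c$ as required. This function is continuous on $\overline\Delta$. Its value at $z=0$ is at least $F_\cL(\gamma(0))-c|\gamma(0)|^2$. Now use \eqref{eq:boundary} and let $\eta\to0$.
\end{proof}

\section{K\"ahler Metrics on Moduli Spaces}

If $H^1(X_s,\cO_{X_s})=0$, then lifts are locally unique and Theorem \ref{thm:psh} already gives Theorem \ref{thm:C}. In general $F_\cL$ depends on $\cL$. We single out a class of lifts by a form of K\"ahler reduction.

\begin{lemma}\label{lem:reduction}
Let $S$ be a contractible Stein space, and let $\cE\to S$ be a holomorphic vector bundle. Let $H$ be a real vector space of holomorphic sections which maps isomorphically onto each fiber. Let $F$ be a continuous psh function on $\cE$ such that $F(\cdot+x)-F$ is pluriharmonic for every $x\in H$.

Then there is a class of local holomorphic sections $\sigma$, called \emph{horizontal}, with the following properties.
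\begin{enumerate}
\item Horizontal sections exist near every point of $S$, and $F\circ\sigma$ is independent of the horizontal section $\sigma$ up to pluriharmonic functions.
\item The class depends only on the affine bundle underlying $\cE$, the action of $H$, and $F$ modulo pluriharmonic functions. It is preserved by base change.
\end{enumerate}
\end{lemma}

\begin{proof}
Averaging the translates of $F$ against a bump function on $H$ changes $F$ by a pluriharmonic function. So we may assume that $F$ has continuous derivatives of all orders along the fibers. Its derivative in the direction $x\in H$ is pluriharmonic. Write it as $\re k_x$, with $k_x$ holomorphic on $\cE$ and linear in $x$. Then
\begin{equation}\label{eq:moment}
2\,\partial F(x)=k_x-i\mu_x
\end{equation}
defines a continuous map $\mu:\cE\to H^*$. Adding a pluriharmonic function to $F$ changes $\mu$ by a constant. We call $\sigma$ horizontal if $\mu\circ\sigma$ is locally constant. Then (2) is clear.

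Since translation by $y\in H$ changes $F$ by a pluriharmonic function, we have $\mu_x(\cdot+y)-\mu_x=b(x,y)$ for a constant bilinear form $b$. On the regular part of $\cE$, equation \eqref{eq:moment} gives $d\mu_x=2\,\iota_xdd^cF$. So $b$ is the restriction of $2dd^cF$ to any fiber. Its kernel $H_0$ is a complex subspace of each fiber, and it spans a holomorphic subbundle $\cE_0$.

For $x\in H_0$, the coefficient of the positive current $dd^cF$ in the direction $(x,\bar x)$ vanishes. Positivity forces $\iota_xdd^cF=0$, so $\mu_x$ is constant. Hence $\mu$ takes values in one coset of $H_0^\perp=b(\cdot,H)$. For $m$ in this coset, $\mu^{-1}(m)$ meets every fiber in a coset of $H_0$.

Let $\cK$ be the kernel of $H\otimes_\bR\cO_S\to\cE$, and extend $k$ and $\mu$ complex linearly in $x$. Since $H\otimes\bC=\cK_s\oplus\overline{\cK_s}$, a real functional is determined by its restriction to $\cK_s$. By \eqref{eq:moment}, we have $k|_\cK=i\mu|_\cK$. Thus $\mu^{-1}(m)$ is defined by the equation $k|_\cK=im|_\cK$. This equation is holomorphic, and it is affine of constant rank on the fibers. So $\mu^{-1}(m)$ is a holomorphic affine subbundle, and it has local sections.

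Let $\sigma,\sigma'$ be horizontal. After translating by an element of $H$, we may assume that they lie in the same level set. Locally $\sigma'-\sigma=\sum z_jx_j$, with $z_j$ holomorphic and $x_j\in H_0$. Then
\[
F\circ\sigma'-F\circ\sigma=\re\int_0^1\sum_jz_j\,(k_{x_j}-i\mu_{x_j})\big(\sigma+r(\sigma'-\sigma)\big)\,dr .
\]
The $\mu_{x_j}$ are constants, so the right side is pluriharmonic.
\end{proof}

\begin{thm}\label{thm:family}
Fix $n$ and $a$. To every polarized family $f:\cX\to S$ of $a$-bounded non-uniruled $n$-folds one can attach continuous psh functions $F$ on small open subsets of $S$, such that:
\begin{enumerate}
\item up to pluriharmonic functions, $F$ is well defined and commutes with base change and with isomorphisms of families;
\item $F$ is strictly psh near every point at which the Kodaira--Spencer map is injective.
\end{enumerate}
\end{thm}

\begin{proof}
Shrink $S$ as in Lemma \ref{lem:lift}, and choose a lift $\cL$. Let $\cE$ be the total space of $R^1f_*\cO_\cX$, and let $H=H^1(X_0,\bR)$. By Hodge theory, $H$ maps isomorphically onto each fiber of $\cE$.

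The family $\cX\times_S\cE$ carries a tautological class in $H^1(\cO)$. Adding its image in $H^1(\PH)$ to the pullback of $\cL$ gives a lift $\widetilde\cL$ over $\cE$. Since $\cE$ is Stein and contractible, $H^1(\cE,\PH)=0$. So the local functions $F_{\widetilde\cL}$ can be glued to a function $\widetilde F$ on $\cE$, which is continuous and psh by Theorem \ref{thm:psh}. Translations by $H$ preserve the isomorphism class of $\widetilde\cL$, by \eqref{eq:PH}. Hence they change $\widetilde F$ by pluriharmonic functions, and Lemma \ref{lem:reduction} applies.

Put $F=\widetilde F\circ\sigma$, with $\sigma$ horizontal. Another choice of $\cL$ translates $\cE$ by a holomorphic section, so (1) follows from Lemma \ref{lem:reduction}. By base change, $F=F_{\sigma^*\widetilde\cL}$ up to a pluriharmonic function. So (2) follows from Theorem \ref{thm:psh}.
\end{proof}

\begin{thm}\label{thm:moduli}
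For every $a\geq1$, the space $M_a$ is K\"ahler.
\end{thm}

\begin{proof}
Cover $M_a$ by small charts $S/G$ as in Theorem \ref{thm:FS}. Theorem \ref{thm:family} gives a continuous strictly psh function $F$ on each $S$. Its translates under $G$ differ from it by pluriharmonic functions. We may therefore replace $F$ by its average, which descends to a continuous function $\overline F$ on $S/G$.

Let $y$ be a local embedding of $S/G$. The pullback of $\overline F-c|y|^2$ to $S$ is psh for small $c>0$. Discs in $S/G$ lift locally to $S$ after a ramified cover, so $\overline F$ is strictly psh by Theorem \ref{thm:reg}(1).

On the overlap of two charts, the difference $\overline F-\overline F{}'$ pulls back to a pluriharmonic function on $S$, by Theorems \ref{thm:FS}(3) and \ref{thm:family}(1). Near a point of $S$, write it as the real part of a holomorphic function, and average that function over the stabilizer. This shows that $\overline F-\overline F{}'$ is pluriharmonic on $M_a$. Now apply Theorem \ref{thm:reg}(2).
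\end{proof}

\begin{cor}\label{cor:main}
\leavevmode
\begin{enumerate}
\item Every relatively compact open subset of $M$ is K\"ahler.
\item The moduli space of non-uniruled polarized projective manifolds with fixed Hilbert polynomial is K\"ahler.
\item A compact complex space with a finite map to $M$ is K\"ahler. If it is Moishezon and has rational singularities, then it is projective.
\end{enumerate}
\end{cor}

\begin{proof}
(1). The open sets $M_a$ increase to $M$, so every compact subset lies in one of them.

(2). This space is the open subset of $M$ consisting of the pairs $(X,2\pi c_1(L))$, with $L$ ample of the given Hilbert polynomial. By Matsusaka's theorem \cite{Mat72}, a fixed multiple of $L$ is very ample, and the embedded manifolds form a bounded family. So $aL\pm K_X$ are ample for a fixed $a$. The Lelong numbers of positive currents in $c_1(L)$ are bounded in terms of the degree of the embedding. Skoda's integrability theorem then bounds $\alpha$ from below. Thus the space lies in some $M_a$.

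(3). A compact space that is finite over a K\"ahler space is K\"ahler \cite{Var89}. A K\"ahler Moishezon space with rational singularities is projective \cite{Nam02}.
\end{proof}

\begin{rem}\label{rem:unbounded}
A connected component of $M$ need not lie in any $M_a$. For example, a generic linear symplectic form on a real four-torus has symplectic two-dimensional subtori of arbitrarily small area. Each of them is an elliptic curve for some compatible complex structure, and $\alpha$ tends to zero with its area. For such components, our argument gives an exhaustion by K\"ahler open sets. It does not give one K\"ahler metric on the whole component, because the class that we construct depends on $a$.
\end{rem}

\begin{thebibliography}{LPWZ26}

\bibitem[BV89]{BV89} D. Barlet and J. Varouchas, \emph{Fonctions holomorphes sur l'espace des cycles}, Bull. Soc. Math. France 117 (1989).

\bibitem[Ber19]{Ber19} R. Berman, \emph{From Monge--Amp\`ere equations to envelopes and geodesic rays in the zero temperature limit}, Math. Z. 291 (2019).

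\bibitem[BBGZ13]{BBGZ13} R. Berman, S. Boucksom, V. Guedj and A. Zeriahi, \emph{A variational approach to complex Monge--Amp\`ere equations}, Publ. Math. IH\'ES 117 (2013).

\bibitem[Bou12]{Bou12} S. Boucksom, \emph{Monge--Amp\`ere equations on complex manifolds with boundary}, in Lecture Notes in Math. 2038, Springer, 2012.

\bibitem[BEGZ10]{BEGZ10} S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{Monge--Amp\`ere equations in big cohomology classes}, Acta Math. 205 (2010).

\bibitem[DHP24]{DHP24} O. Das, C. Hacon and M. P\u{a}un, \emph{On the 4-dimensional minimal model program for K\"ahler varieties}, Adv. Math. 443 (2024).

\bibitem[Dem92]{Dem92} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem[DK01]{DK01} J.-P. Demailly and J. Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).

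\bibitem[DN]{DN} R. Dervan and P. Naumann, \emph{Moduli of polarised manifolds via canonical K\"ahler metrics}, arXiv:1810.02576.

\bibitem[DGG23]{DGG23} E. Di Nezza, V. Guedj and H. Guenancia, \emph{Families of singular K\"ahler--Einstein metrics}, J. Eur. Math. Soc. 25 (2023).

\bibitem[Dup76]{Dup76} J. Dupont, \emph{Simplicial de Rham cohomology and characteristic classes of flat bundles}, Topology 15 (1976).

\bibitem[FN80]{FN80} J. E. Forn\ae ss and R. Narasimhan, \emph{The Levi problem on complex spaces with singularities}, Math. Ann. 248 (1980).

\bibitem[Fuj84]{Fuj84} A. Fujiki, \emph{Coarse moduli space for polarized compact K\"ahler manifolds}, Publ. RIMS 20 (1984).

\bibitem[FS90]{FS90} A. Fujiki and G. Schumacher, \emph{The moduli space of extremal compact K\"ahler manifolds and generalized Weil--Petersson metrics}, Publ. RIMS 26 (1990).

\bibitem[Fuj22]{Fuj22} O. Fujino, \emph{Minimal model program for projective morphisms between complex analytic spaces}, arXiv:2201.11315.

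\bibitem[GZ17]{GZ17} V. Guedj and A. Zeriahi, \emph{Degenerate complex Monge--Amp\`ere equations}, EMS Tracts in Math. 26, 2017.

\bibitem[HLR26]{HLR26} C. Hacon, Y. Li and S. Rao, \emph{On pseudo-effectivity and volumes of adjoint classes in K\"ahler families with projective central fiber}, arXiv:2602.04158.

\bibitem[HX26]{HX26} C. Hacon and L. Xie, \emph{On the K\"ahler MMP and the transcendental base-point-free theorem}, arXiv:2607.24986.

\bibitem[Izu85]{Izu85} S. Izumi, \emph{A measure of integrity for local analytic algebras}, Publ. RIMS 21 (1985).

\bibitem[Jia26]{Jia26} X. Jiang, \emph{Quasi-projective moduli for polarized klt good minimal models}, arXiv:2605.09898.

\bibitem[Kaw99]{Kaw99} Y. Kawamata, \emph{Deformations of canonical singularities}, J. Amer. Math. Soc. 12 (1999).

\bibitem[Kol06]{Kol06} J. Koll\'ar, \emph{Non-quasi-projective moduli spaces}, Ann. of Math. 164 (2006).

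\bibitem[Kol21]{Kol21} J. Koll\'ar, \emph{Deformations of varieties of general type}, Milan J. Math. 89 (2021).

\bibitem[KM92]{KM92} J. Koll\'ar and S. Mori, \emph{Classification of three-dimensional flips}, J. Amer. Math. Soc. 5 (1992).

\bibitem[LPWZ26]{LPWZ26} Y. Li, M. P\u{a}un, Z. Wang and X. Zhou, \emph{Psh variation of singular K\"ahler--Einstein metrics and invariance of plurigenera for smooth K\"ahler families}, arXiv:2610.07826.

\bibitem[Mat72]{Mat72} T. Matsusaka, \emph{Polarized varieties with a given Hilbert polynomial}, Amer. J. Math. 94 (1972).

\bibitem[Nak04]{Nak04} N. Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs 14, 2004.

\bibitem[Nam02]{Nam02} Y. Namikawa, \emph{Projectivity criterion of Moishezon spaces and density of projective symplectic varieties}, Internat. J. Math. 13 (2002).

\bibitem[Ou25]{Ou25} W. Ou, \emph{A characterization of uniruled compact K\"ahler manifolds}, arXiv:2501.18088.

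\bibitem[PT]{PT} C.-M. Pan and A. Trusiani, \emph{K\"ahler--Einstein metrics on families of Fano varieties}, J. Reine Angew. Math. (2025).

\bibitem[P\u{a}u08]{Pau08} M. P\u{a}un, \emph{Regularity properties of the degenerate Monge--Amp\`ere equations on compact K\"ahler manifolds}, Chinese Ann. Math. Ser. B 29 (2008).

\bibitem[P\u{a}u17]{Pau17} M. P\u{a}un, \emph{Relative adjoint transcendental classes and Albanese map of compact K\"ahler manifolds with nef Ricci curvature}, Adv. Stud. Pure Math. 74 (2017).

\bibitem[Sch84]{Sch84} G. Schumacher, \emph{Moduli of polarized K\"ahler manifolds}, Math. Ann. 269 (1984).

\bibitem[Sch12]{Sch12} G. Schumacher, \emph{Positivity of relative canonical bundles and applications}, Invent. Math. 190 (2012).

\bibitem[ST04]{ST04} G. Schumacher and H. Tsuji, \emph{Quasi-projectivity of moduli spaces of polarized varieties}, Ann. of Math. 159 (2004).

\bibitem[Stacks]{Stacks} The Stacks Project Authors, \emph{The Stacks Project}.

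\bibitem[Var89]{Var89} J. Varouchas, \emph{K\"ahler spaces and proper open morphisms}, Math. Ann. 283 (1989).

\bibitem[Vie95]{Vie95} E. Viehweg, \emph{Quasi-projective moduli for polarized manifolds}, Springer, 1995.

\end{thebibliography}

\end{document}
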